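\documentclass[a4paper]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\BQ}{\mathbb{Q}}\newcommand{\BZ}{\mathbb{Z}}\newcommand{\BF}{\mathbb{F}}
\newcommand{\BP}{\mathbb{P}}\newcommand{\BE}{\mathbb{E}}\newcommand{\BC}{\mathbb{C}}
\newcommand{\CO}{\mathcal{O}}\newcommand{\CF}{\mathcal{F}}\newcommand{\CN}{\mathcal{N}}
\newcommand{\CC}{\mathcal{C}}\newcommand{\CH}{\mathcal{H}}\newcommand{\CP}{\mathcal{P}}
\newcommand{\CJ}{\mathcal{J}}\newcommand{\CY}{\mathcal{Y}}\newcommand{\CV}{\mathcal{V}}
\newcommand{\CX}{\mathcal{X}}\newcommand{\CZ}{\mathcal{Z}}\newcommand{\CA}{\mathcal{A}}
\newcommand{\CE}{\mathcal{E}}\newcommand{\CT}{\mathcal{T}}
\newcommand{\fl}{\mathfrak{l}}\newcommand{\fp}{\mathfrak{p}}\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fL}{\mathfrak{L}}\newcommand{\fP}{\mathfrak{P}}\newcommand{\fQ}{\mathfrak{Q}}
\newcommand{\ft}{\mathfrak{t}}\newcommand{\sm}{\mathsf{m}}
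\newcommand{\RH}{\mathrm{H}}\newcommand{\Gal}{\mathrm{Gal}}\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\loc}{\operatorname{loc}}\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\cyc}{\mathrm{cyc}}\newcommand{\tor}{\mathrm{tor}}
\newcommand{\ov}{\overline}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title{Selmer groups and points of low degree on twisted Fermat curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11G30; 11D41; 11G10; 11R34}

\begin{abstract}
Let $p\geq 5$ be a prime, regular or not. We determine all algebraic points of degree less than $p^2/18$ on the Fermat curve $X^p+Y^p=\delta$, for all $\delta$ outside a set of density zero. In particular, for $p\geq 17$ almost every such curve has exactly one point of degree less than $p-1$, as the twisted analogue of a question of Debarre and Klassen predicts. We also show that a $\mu_p$-stable subvariety of codimension at least two in the Jacobian of a Fermat quotient has only torsion rational points in almost every twist. Both results follow from a theorem on the position of the $p$-adic Selmer groups in the Lie algebras of the Jacobian varieties: they almost always have dimension at most one, and their directions jointly avoid any given closed set of measure zero.
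\end{abstract}
\maketitle

\noindent{\bf Notations.} Throughout, $p\geq 5$ is a prime and $g=(p-1)/2$. We fix a generator $\omega$ of $\mu_p$ and put $K=\BQ(\omega)$, $\CO=\BZ_p[\omega]$ and $\Pi=\omega-1$. The absolute Galois group of a field $M$ is $G_M$. We write $\chi_\cyc$ for the $p$-adic cyclotomic character, $\theta$ for its reduction modulo $p$, and $e(\cdot)$ for the standard character of $\BQ_p/\BZ_p$. The letter $\delta$ denotes a positive $p$-th power-free integer, and \emph{almost all} means all outside a set of natural density zero.

\section{Introduction}

Let $F_\delta$ be the smooth projective curve with affine equation
\[X^p+Y^p=\delta,\]
and let $J_\delta$ be its Jacobian variety. The curve has the rational point $\infty=(1:-1:0)$, so it is everywhere locally soluble. For positive integers $r,s,t$ with $r+s+t=p$, the functions $x=X^p$ and $y=X^rY^s$ map $F_\delta$ onto the curve
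\[C_{r,s,t;\delta}:\ y^p=x^r(\delta-x)^s\]
of genus $g$, whose Jacobian variety we denote by $J_{r,s,t;\delta}$. The automorphism $[\omega](X,Y)=(\omega X,\omega Y)$ acts on all these varieties, and they are the twists by this action of the ones with $\delta=1$. Thus a $\mu_p$-stable subvariety $W$ of $J_{r,s,t;1}$, defined over $\BQ$, has a twist $W_\delta\subset J_{r,s,t;\delta}$.

Descent on these Jacobian varieties has mainly served to find the points of small degree on the curves. For $\delta=1$, Gross and Rohrlich \cite{GR}, building on Faddeev \cite{Fad}, found the points of degree at most $g$ when $p\leq 11$. Klassen and Tzermias \cite{KT,Tze} went further for $p=5,7$. For $p\geq 7$, Debarre and Klassen \cite{DK} proved that there are finitely many points of degree at most $p-2$, and they asked whether these all lie on the line $X+Y=1$. For varying $\delta$, Diaconu and Tian \cite{DT} obtained infinitely many twists without nontrivial points over totally real fields.

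The difficulty for larger $p$ is that the first descent gives too large a group. Shu \cite{Shu} computed the root numbers of $J_{r,s,t;\delta}$ and proved that they are equidistributed, so one expects rank $0$ or $1$. Shu also determined the $\Pi$-Selmer group over $K$ when $p$ is regular and the primes of $K$ dividing $\delta$ are fixed by complex conjugation. Its dimension is $p/4+O(1)$ plus the number of these primes. For $p=3$, Koymans and Smith \cite{KS} explain why such growth obstructs the method of Smith \cite{Smi} for higher descents, and they carry out the second descent.

We treat the descents of all orders, for every $p\geq 5$, and obtain the following.

\begin{thm}\label{main}
For almost all $\delta$, every effective $\BQ$-rational divisor of degree $d<p^2/18$ on $F_\delta$ is linearly equivalent to $d\cdot\infty$.
\end{thm}

So every closed point of such a degree, other than $\infty$, is the zero divisor of a polynomial in $X/(X+Y)$ and $1/(X+Y)$, and its degree has the form $a(p-1)+bp$ with $a,b\geq 0$. In particular, the twisted analogue of the question of Debarre and Klassen almost always has a positive answer.

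\begin{coro}\label{dk}
Suppose $p\geq 17$. For almost all $\delta$, the only point of $F_\delta(\ov\BQ)$ of degree less than $p-1$ is $\infty$, and every point of degree $p-1$ lies on a rational line through $\infty$.
\end{coro}

For the quotient curves we reach the degree $g-2$, and the result holds for arbitrary subvarieties.

\begin{thm}\label{subvar}
Let $W\subset J_{r,s,t;1}$ be a $\mu_p$-stable closed subvariety over $\BQ$ of codimension at least two. Then $W_\delta(\BQ)\subset J_{r,s,t;\delta}[\Pi]$ for almost all $\delta$. In particular, for almost all $\delta$, every effective $\BQ$-rational divisor of degree at most $g-2$ on $C_{r,s,t;\delta}$ is linearly equivalent to an effective divisor supported on the three points $x=0,\delta,\infty$.
\end{thm}

\begin{remark}
By Riemann--Roch, the last assertion fails in degree $g$ whenever $J_{r,s,t;\delta}(\BQ)$ is infinite, which the Birch and Swinnerton-Dyer conjecture predicts for half of all $\delta$. We do not settle the degree $g-1$. For the same reason the bound in Theorem \ref{main} should be of the right order in $p$, though we do not expect $1/18$ to be optimal. For $d=1$ and $p\geq 7$, Theorem \ref{main} also follows from the $abc$ conjecture. We use no input of that kind.
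\end{remark}

A bound for the rank would not show that a generator misses $W_\delta$. We need to know where the Selmer groups lie. For $1\leq j\leq g$ put
\[A_{j,\delta}=J_{j,p-1-j,1;\delta},\qquad \mathrm S_j(\delta)=\BQ_p\otimes_{\BZ_p}\varprojlim_n\Sel({A_{j,\delta}}_{/\BQ},p^n).\]
Every $J_{r,s,t;\delta}$ is isomorphic to one of the $A_{j,\delta}$. Localization at $p$ followed by the logarithm maps $\mathrm S_j(\delta)$ to the Lie algebra $\ft_j$ of $A_{j,\delta}(\BQ_p)$. This space has dimension $g$ and depends only on the class of $\delta$ in $\BQ_p^\times/\BQ_p^{\times p}$.

\begin{thm}\label{lines}
Let $\delta$ vary in a fixed class of $\BQ_p^\times/\BQ_p^{\times p}$.
\begin{itemize}
\item[1.] For almost all $\delta$, each $\mathrm S_j(\delta)$ has dimension at most one and injects into $\ft_j$.
\item[2.] Let $\CJ\subset\{1,\dots,g\}$ be nonempty and let $Z\subset\prod_{j\in\CJ}\BP(\ft_j)(\BQ_p)$ be closed and of measure zero. The set of $\delta$ for which the $\mathrm S_j(\delta)$, $j\in\CJ$, are lines forming a point of $Z$ has density zero.
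\end{itemize}
\end{thm}

The use of Selmer groups in Chabauty's method goes back to McCallum's work on Fermat curves \cite{McC}. The comparison of Selmer classes with the projectivized logarithm of a curve is due to Poonen and Stoll \cite{PS}. For quadratic and cubic points on a positive proportion of odd degree hyperelliptic curves, see \cite{GM,LS}.

In \S 2 we collect the facts we need on the Tate modules. In \S 3 we sort the integers into products of sets of primes. For each product we give a presentation of a pro-$p$ Galois group, in the style of Koch \cite{Koch}, in which the product of the local relators is exactly $1$.

In \S 4 we prove the main estimate. The cohomology of a twist is computed by a matrix $B(\delta)$. Modulo $\Pi^k$, its entries are sums of terms which each involve fewer than $k$ prime factors of $\delta$. The next digit involves the Milnor invariants of $k$ primes, in the sense of Morishita \cite{Mor}, and we show that these do not correlate with functions of fewer primes. The idea of taking iterated differences over a grid of primes and governing them by a nilpotent extension is Smith's \cite{Smi}. Our estimate is an analogue in $k$ variables of the trilinear bound for R\'edei symbols in \cite{KS}. It is strong enough to allow conditioning on the whole matrix modulo $\Pi^k$, which is why the size of the first Selmer group does no harm.

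In \S 5 we deduce Theorem \ref{lines}. In the final section we prove the results on points, using theorems of Ax \cite{Ax} and of G. Smith and Vogt \cite{SV}.

\section{The Jacobian Varieties of Fermat Curves}

\subsection{Tate modules and twists}
Each quotient $C_{r,s,t;\delta}$ of $F_\delta$ coincides with one having $t=1$, and exchanging $X$ and $Y$ exchanges $r$ and $s$. The decomposition of the Fermat Jacobian \cite{Fad,GR} therefore gives a $\mu_p$-equivariant isogeny over $\BQ$
\begin{equation}\label{isog}
J_\delta\longrightarrow A_{1,\delta}^2\times\cdots\times A_{g-1,\delta}^2\times A_{g,\delta}.
\end{equation}
Let $T_j$ be the $p$-adic Tate module of $A_{j,1}$, which is free of rank one over $\CO$. Put $V_j=T_j[1/p]$ and $V=\bigoplus_jV_j$. The action $\rho$ of $G_\BQ$ on $V$ is $\CO$-semilinear and unramified outside $p$. The group $A_{j,\delta}[\Pi]$ is generated by the difference of the rational points $x=0$ and $x=\infty$. So $G_K$ acts on $T_j$ by a character $\phi_j$ with values in $1+\Pi\CO$. Let $R\subset\CO^g$ be the $\CO$-algebra generated by $\rho(G_K)$.

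\begin{lem}\label{order}
The ring $R$ has finite index in $\CO^g$.
\end{lem}
\begin{proof}
We must show that the $\phi_j$ are distinct; compare \cite{KR}. The character $\phi_j$ determines the CM type of $A_{j,1}$, and hence the function
\[h\longmapsto\{hj/p\}+\{h(p-1-j)/p\}+\{h/p\}\]
on $\BF_p^\times$, where braces denote fractional parts. Since $B_{1,\psi}\neq 0$ for odd Dirichlet characters $\psi$, this function determines $\psi(j)+\psi(p-1-j)+\psi(1)$ for all odd $\psi$. No two of $j,p-1-j,1$ are opposite modulo $p$, so these sums determine $j$.
\end{proof}

Fix a basis of $\BZ_p(1)$. The sum of the Weil pairings is an alternating form $\langle\ ,\ \rangle:V\times V\to\BQ_p$ with multiplier $\chi_\cyc$, perfect on each $T_j$. It satisfies $\langle ax,y\rangle=\langle x,\ov ay\rangle$ for $a\in\CO^g$, and $\ov R=R$. We extend it to $V^m$ as an orthogonal sum.

Fix $G_{\BQ_p}\subset G_\BQ$ and an element of it which generates $\Gal(K/\BQ)$. This element fixes exactly one $p$-th root of each rational number $a\neq 0$. Let $\chi_a:G_\BQ\to\mu_p$ be the Kummer cocycle of that root. It is multiplicative in $a$, and its restriction to $G_{\BQ_p}$ depends only on the class of $a$ in $\BQ_p^\times/\BQ_p^{\times p}$. The Tate module $V_{j,\delta}$ of $A_{j,\delta}$ is $V_j$ with the action $\rho_\delta=\chi_\delta\rho$.

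\subsection{Torsion points}
In the coordinates $X'=X/(X+Y)$ and $Y'=1/(X+Y)$, the curve $F_\delta\setminus\{\infty\}$ is
\begin{equation}\label{model}
\delta Y'^p=X'^p+(1-X')^p .
\end{equation}
The right side has degree $p-1$, and its roots are the conjugates of $1/(1-\omega)$.

\begin{lem}\label{torsion}
If $\delta$ has two prime factors other than $p$, then $J_{r,s,t;\delta}(\BQ)_\tor=J_{r,s,t;\delta}[\Pi]$ and $J_\delta(\BQ)_\tor=0$.
\end{lem}
\begin{proof}
The untwisted varieties have good reduction outside $p$. So for $p\neq\ell\mid\delta$, the inertia group at $\ell$ acts on the prime-to-$\ell$ torsion of the twists through its surjection $\chi_\delta$ onto $\mu_p$. Using two such $\ell$, we see that rational torsion points are killed by $\Pi$. By \cite[Proposition 3.2]{Sch}, applied to (\ref{model}), $J_\delta[\Pi]$ is the quotient of $\BF_p[\Gal(K/\BQ)]$ by the norm element. This module has no invariants.
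\end{proof}

\subsection{Local and global cohomology}
The module $V_{j,\delta}$ has no invariants over any nonarchimedean local field. By local duality and the Euler characteristic formula, its local $\RH^1$ vanishes at the places prime to $p$, while
\[\CH_j=\RH^1(\BQ_p,V_{j,\delta})\]
is a quadratic space of dimension $2g$ under the Tate pairing. The Kummer map identifies $\ft_j$ with a Lagrangian, that is, an isotropic subspace of dimension $g$. Let $\RH^1_j(\delta)$ be the space of classes in $\RH^1(\BQ,V_{j,\delta})$ unramified outside $p\delta$. By Poitou--Tate duality,
\[\Lambda_j(\delta)=\loc\RH^1_j(\delta)\subset\CH_j\]
is also a Lagrangian. The Selmer group $\mathrm S_j(\delta)$ is the inverse image of $\ft_j$ in $\RH^1_j(\delta)$.

\section{Galois Groups with Restricted Ramification}

Fix a finite set $S_0$ of rational primes, containing $p$, such that the primes above $S_0$ generate the class group of $K$. For a number field $M$, let $M^\sharp$ be its maximal elementary abelian $p$-extension unramified outside $S_0$. Let $L_0$ be the field cut out by $\rho:G_K\to(R/\Pi R)^\times$, and put
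\[L=L_0^\sharp,\qquad L_1=L^\sharp,\qquad \Gamma=\Gal(L/\BQ),\qquad\Gamma_0=\Gal(L/K).\]
These fields are Galois over $\BQ$ and are $p$-extensions of $K$. They depend only on $p$ and $S_0$.

\subsection{Boxes}
Let $H$ be large, $\nu=\log\log H$ and $y_0=\exp\exp\sqrt\nu$. Cut $(y_0,\infty)$ into consecutive intervals of the form $(y,(1+\nu^{-2})y]$. A \emph{box} is a set
\[\{d_0\ell_1\cdots\ell_n:\ \ell_i\in P_i\}.\]
Here $d_0$ is $p$-th power-free with no prime factor above $y_0$. Each $P_i$ is the set of primes in one of the intervals with a prescribed Frobenius class in $\Gal(L_1/\BQ)$, and the $n$ intervals are distinct. Distinct boxes are disjoint, and $\#P_i\geq y_0^{1/2}$.

Put $s_i=\log\log\min P_i$. An index $i$ is \emph{split} if its Frobenius class is trivial, and \emph{moderate} if $s_i\leq\nu-2\sqrt\nu$. A box is \emph{typical} if it lies in $[1,2H]$ and the following hold.
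\begin{itemize}
\item[(B1)] We have $n\leq 2\nu$ and $\log d_0\leq\exp(2\sqrt\nu)$. There are at most $3\sqrt\nu$ primes dividing $d_0$, and at most $3\sqrt\nu$ indices which are not moderate.
\item[(B2)] There is a split index $q$ with $s_q\geq\nu-\sqrt\nu$.
\item[(B3)] For each $a\in\{1,4,7\}$, at least $\nu/(20[L_1:\BQ])$ split indices satisfy $a\leq 10s_i/\nu\leq a+1$.
\end{itemize}

\begin{lem}\label{boxes}
All but $o(H)$ of the integers $\delta\leq H$ lie in typical boxes.
\end{lem}
\begin{proof}
The sum of $1/\ell$ over one interval is $O(\nu^{-2})$. So only $O(H/\nu)$ integers up to $H$ have two prime factors, counted with multiplicity, in one interval. The mean of $\log d_0$ is $O(\log y_0)$. The conditions on numbers of primes follow from the Tur\'an--Kubilius inequality and Mertens' theorem for $L_1$. Finally $(1+\nu^{-2})^{2\nu}<2$.
\end{proof}

From now on we fix a typical box with the uniform probability measure, and we take $H$ sufficiently large. All estimates are uniform in the box.

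\begin{lem}\label{cheb}
Let $M\supset L_1$ be a $p$-extension of $K$ of bounded degree, Galois over $\BQ$. Suppose that the product $D$ of its ramified primes satisfies $\log\log D\leq s_i-\frac12\sqrt\nu$. Then the Frobenius element of a random prime of $M$ above a random $\ell\in P_i$ is equidistributed in the inverse image of the class of $P_i$, with error $O(\exp(-\nu^5))$.
\end{lem}
\begin{proof}
Let $D_M$ be the absolute discriminant, so that $\log D_M\ll\log D$. By \cite[Theorem 1.1]{TZ}, if $\log y/\log D_M$ is large, the number of primes up to $y$ with Frobenius class $C$ is
\[\frac{\#C}{[M:\BQ]}\bigl(\mathrm{Li}(y)\pm\mathrm{Li}(y^\beta)\bigr)\Bigl(1+O\bigl(\exp(-c\log y/\log D_M)+\exp(-c\sqrt{\log y})\bigr)\Bigr).\]
The term with $\beta$ is present only if $\zeta_M$ has an exceptional zero $\beta$. By \cite[Theorem 3]{Sta}, such a zero comes from a quadratic subfield of $M$. That field lies in $K$, so $1-\beta\gg 1$. Apply the formula at both ends of the interval.
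\end{proof}

\subsection{Generic twists}
We call $\delta=d_0\ell_1\cdots\ell_n$ \emph{generic} if it has the following property. Let $\psi:G_L\to\BF_p$ be a character unramified outside $S_0$ and $\delta$. Suppose that $\psi$ vanishes on the decomposition groups above $\ell_i$ for all moderate $i$, with at most two exceptions. Then $\psi$ is unramified outside $S_0$.

\begin{lem}\label{generic}
A random $\delta$ is generic with probability $1-o(1)$.
\end{lem}
\begin{proof}
Fix the set $E$ of exceptions, for which there are $O(\nu^2)$ choices. One of the three ranges in (B3) is at distance at least $\nu/10$ from each $s_i$ with $i\in E$. Let $I$ be the set of split indices in that range. A counterexample $\psi$ can ramify only at $S_0$ and at the set $\Sigma$ formed by the other primes dividing $d_0$ and the $\ell_i$ with $i\in E$ or $i$ not moderate. We have $\#\Sigma=O(\sqrt\nu)$.

\smallskip\noindent{\bf Case I.} \emph{$\psi$ is unramified at all indices above the range.} Fix the $\ell_i$ with $i\notin I$. There are $\exp(O(\sqrt\nu))$ possible $\psi$, and none of them factors through $\Gal(L_1/L)$. By Lemma \ref{cheb}, each vanishes on the decomposition groups above all the $\ell_i$, $i\in I$, with probability at most $2^{-\#I}$.

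\smallskip\noindent{\bf Case II.} \emph{$\psi$ ramifies at an index $a$ above the range.} Fix the $\ell_i$ with $i\in I$, and a prime $\fL_i$ of $L$ above each. Since $\fL_i$ splits in $L^\sharp$, class field theory provides an element of $L^\times$ which is a $p$-th power above $S_0$ and whose valuation is prime to $p$ only at $\fL_i$. Let $\kappa_i:G_L\to\BF_p$ be its Kummer character. The reciprocity law for $\psi\cup\kappa_i$ gives
\begin{equation}\label{link}
\sum_{\fP\mid\Sigma}c_\fP\,\kappa_i(\Fr_\fP)=0\qquad(i\in I),
\end{equation}
where $c_\fP\in\BF_p$ is independent of $i$ and is nonzero exactly when $\psi$ ramifies at $\fP$.

For each index occurring in $\Sigma$, fix an element of its Frobenius class in $\Gamma$, choose at random a prime of $L$ above the corresponding $\ell$ with this Frobenius element, and label the other primes above $\ell$ as its translates. Then there are $\exp(O(\sqrt\nu))$ possible patterns $(c_\fP)$. Fix one, and let $\fP_a$ be the chosen prime above $\ell_a$.

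Let $\kappa$ be a nontrivial linear combination of the $\kappa_i$, and let $M$ be the Galois closure of the compositum of $L_1$ with the field of $\kappa$. If $\sigma\in\Gal(M/\BQ)$ is a Frobenius element above $\fP_a$ and $f$ is the residue degree of $\fP_a$, then $\Fr_{\gamma\fP_a}=\gamma\sigma^f\gamma^{-1}$. Replacing $\sigma$ by $z\sigma$, with $z\in\Gal(M/L_1)$, therefore changes $\sum_{\fP\mid\ell_a}c_\fP\kappa(\Fr_\fP)$ by
\[\sum_{\gamma\in\Gamma}c_{\gamma\fP_a}\,\kappa(\gamma z\gamma^{-1}).\]
Choose $i$ such that $\kappa_i$ occurs in $\kappa$, and $\gamma$ with $c_{\gamma\fP_a}\neq 0$. If $z$ generates the inertia group at $\gamma^{-1}\fL_i$, exactly one term of the last sum is nonzero. By Lemma \ref{cheb} for the index $a$ and orthogonality of characters, (\ref{link}) holds with probability $p^{-\#I}+O(\exp(-\nu^5))$.

Since $\#I\gg\nu$, the union bound proves the lemma.
\end{proof}

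\subsection{A presentation with an exact product formula}\label{pres}
Let $S$ be the set of primes of $K$ above $S_0$, $d_0$ and all the $P_i$. Let $G$ be the Galois group of the maximal pro-$p$ extension of $K$ unramified outside $S$. Let $S(\delta)\subset S$ consist of the primes dividing $\delta$ which are not above $S_0$. We reserve the letter $\fp$ for primes above $S_0$.

The primes of $L$ above $S(\delta)$ will be called \emph{letters}. We label them independently of $\delta$. For each index $i$ fix $\varphi_i\in\Gamma$ in its Frobenius class, and above each $\ell\in P_i$ fix a prime of $L$ with Frobenius element $\varphi_i$. This identifies the primes of $L$ above $\ell$ with $\CY_i=\Gamma/\langle\varphi_i\rangle$, and the primes of $K$ above $\ell$ with the $\Gamma_0$-orbits in $\CY_i$. Choose one letter in each orbit. For $\fl\mid\ell$, let $Y_\fl$ be the chosen letter above $\fl$, and fix a place $w_\fl$ of $\ov\BQ$ above it. For the other $\fl\in S$ fix any place $w_\fl$, using at $p$ the place already chosen. In this way the sets $S(\delta)$ are identified with each other, and so are the sets of letters.

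For $\fl\in S$, the maximal pro-$p$ quotient $G_\fl$ of the local Galois group is a Demushkin group. It has a minimal presentation by a free pro-$p$ group $\CF_\fl$ with one relator $r_\fl$. If $\fl\mid\ell\notin S_0$, we take
\[r_\fl=\sigma_\fl\tau_\fl\sigma_\fl^{-1}\tau_\fl^{-\mathrm N\fl},\]
where $\sigma_\fl$ is a Frobenius element and $\tau_\fl$ generates inertia with $\chi_\ell(\tau_\fl)=\omega$. Identify $\mu_p$ with $\BF_p$ using $\omega$. Evaluation on $r_\fl$ is then the invariant map on $\RH^2(G_\fl,\BF_p)$, up to a sign independent of $\fl$; one sees this on the cup product of $\chi_\ell$ with an unramified character. We normalize the $r_\fp$ to have the same property.

Let $\mathcal I$ be the kernel of $\chi_\cyc:\BZ_p[[\CF_\fl]]\to\BZ_p$. We need the following fact.
\begin{equation}\label{fox}
\text{The Fox derivatives of $r_\fl$ lie in $\mathcal I$ and span $\mathcal I/(p\mathcal I+\mathcal I^2)$.}
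\end{equation}
The first part expresses the surjectivity of $\RH^1(G_\fl,\BZ_p(1))\to\RH^1(G_\fl,\mu_p)$, and the second expresses the nondegeneracy of the cup product \cite{Lab}.

\begin{prop}\label{presentation}
There are a free pro-$p$ group $\CF$ with a surjection onto $G$, lifts $\iota_\fl:\CF_\fl\to\CF$ of the maps $\CF_\fl\to G$, and exponents $e_\fl\in 1+p\BZ_p$, with the following properties.
\begin{itemize}
\item[1.] The $\iota_\fl(\tau_\fl)$ with $\fl\nmid S_0$, together with a set $\CX$ of bounded size, form a basis of $\CF$.
\item[2.] The $\iota_\fl(r_\fl)$ normally generate the kernel $\CN$ of $\CF\to G$.
\item[3.] For a fixed ordering of $S$, we have $\prod_{\fl\in S}\iota_\fl(r_\fl)^{e_\fl}=1$.
\end{itemize}
\end{prop}
\begin{proof}
Take a minimal presentation $\CF\to G$ and any lifts. Put $\CN_1=\CN$ and $\CN_{i+1}=\CN_i^p[\CN_i,\CF]$. The choice of $S_0$ has three consequences. First, $\RH^1(G,\BF_p)$ is the group of $S$-units modulo $p$-th powers, and the valuations outside $S_0$ can be prescribed freely. This gives (1) for every choice of lifts. Second, the images of the $G_\fl$ generate $G$. Third, $\RH^2(G,\BF_p)$, which is dual to $\CN_1/\CN_2$, embeds in the Brauer group of the ring of $S$-integers. So the Hasse principle gives (2) for every choice of lifts, and the reciprocity law puts the product in (3) in $\CN_2$.

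Suppose that the product lies in $\CN_{i+1}$ for some $i\geq 1$. We move it into $\CN_{i+2}$. Since $\CN$ lies in the Frattini subgroup, $[\CN_i,\CN]\subset\CN_{i+2}$, and so $\CN_i/\CN_{i+2}$ is a $G$-module. Put $\mathrm{gr}_i=\CN_i/\CN_{i+1}$. The maps
\[\pi(n)=n^p,\qquad\partial_f(n)=fnf^{-1}n^{-\chi_\cyc(f)}\quad(f\in G)\]
are homomorphisms $\mathrm{gr}_i\to\mathrm{gr}_{i+1}$ whose images generate. They satisfy $\pi\partial_f=\partial_f\pi$ and $\partial_{ff'}=\partial_f+\partial_{f'}$. Hence
\[\mathrm{gr}_{i+1}=\pi^i\,\mathrm{gr}_1+\sum_{\fl\in S}\sum_{f\in G_\fl}\partial_f\,\mathrm{gr}_i .\]
By adding multiples of $p^i$ to the $e_\fl$, we can alter the product by any element of $\pi^i\mathrm{gr}_1$. If we multiply the lifts of the generators $f$ of $\CF_\fl$ by elements $n_f\in\CN_i$, we alter it modulo $\CN_{i+2}$ by $\sum_f(\partial r_\fl/\partial f)n_f$. By (\ref{fox}) this can be any element of $\sum_f\partial_f\mathrm{gr}_i$. So the required correction exists. The successive corrections converge.
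\end{proof}

We replace $r_\fl$ by $r_\fl^{e_\fl}$ and omit the $\iota_\fl$. Then (\ref{fox}) still holds, and
\begin{equation}\label{product}
\prod_{\fl\in S}r_\fl=1\quad\text{in }\CF.
\end{equation}

\section{Equidistribution of the Higher Pairings}

In this section implied constants may depend on the integers $k$ and $m$ below.

\subsection{Cocycles as affine actions}
A \emph{lattice} is a finitely generated $R$-submodule $N$ of $V^m$. A \emph{vector} $u$ in $N$ is a family of elements $u_x$ $(x\in\CX)$ and $u_\fl$ $(\fl\in S(\delta))$ of $N$, called its coordinates. By \S\ref{pres}, this notion does not depend on $\delta$. For each $\delta$, a vector defines an affine action of $\CF$ on $N$ with linear part $\rho_\delta$:
\begin{equation}\label{affine}
x\cdot z=\rho_\delta(x)z+u_x,\qquad\tau_\fl\cdot z=u_\fl+\chi_\delta(\tau_\fl)(z-u_\fl)\quad(\fl\in S(\delta)),
\end{equation}
the other $\tau_\fl$ acting trivially. The map $u^\delta(f)=f\cdot 0$ is a crossed homomorphism. For $\fl\in S(\delta)$,
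\begin{equation}\label{tame}
u^\delta(r_\fl)=e_\fl(1-\chi_\delta(\tau_\fl))(\sigma_\fl\cdot u_\fl-u_\fl).
\end{equation}
Conjugating the action by a translation changes $u^\delta$ by a coboundary. We fix one $\fl_0\in S(\delta)$ and call $u$ \emph{normalized} if $u_{\fl_0}=0$.

Consider the values of $u^\delta$ on the $r_\fl$ with $\fl\in S(\delta)$, and on the generators of the $\CF_\fp$. They are obtained from $u$ by a matrix $B(\delta)$ over $R$ with $O(\nu)$ rows and columns. A \emph{cell of level $k$} is a fibre of the map
\[\delta\longmapsto\bigl((\chi_\delta(x))_{x\in\CX},\ (\chi_\delta|_{G_\fp})_\fp,\ B(\delta)\bmod\Pi^kR\bigr).\]
There are $\exp(O(\nu^2))$ such cells.

We call $u$ a \emph{$k$-cocycle} in $N$ if $u^\delta(r_\fl)\in\Pi^kN$ for all $\fl\in S$. This condition depends only on the cell of level $k$. By Proposition \ref{presentation}, it says that $u^\delta$ modulo $\Pi^kN$ is a cocycle on $G$. Conversely, a cocycle $G_K\to N/\Pi^kN$ arises in this way if it is unramified outside $S_0$ and $\delta$ and maps the inertia groups at $S(\delta)$ into $\Pi N/\Pi^kN$. For $k=\infty$ we simply say \emph{cocycle}.

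Let $u$ be a $k$-cocycle with $k\geq 3$. For a place $w=\gamma w_\fl$ with $\gamma\in G_K$ and $\fl\in S(\delta)$, put $u_w=\gamma\cdot u_\fl$. By (\ref{tame}), $u_w$ is well defined modulo $\Pi^{k-1}N$, and it is fixed modulo $\Pi^{k-1}N$ by the decomposition group of $w$. The affine action on $N/\Pi N$ is independent of $\delta$. It is unramified outside $S_0$, and $G_{L_0}$ acts by translations, so it factors through $\Gamma_0$. Hence $u_w$ modulo $\Pi N$ depends only on the letter $Y$ below $w$, and we denote it by $\bar u(Y)$. We extend $\bar u$ linearly to formal differences $\alpha=Y-Y'$.

\begin{lem}\label{spread}
Let $u$ be a $3$-cocycle for a generic $\delta$, and let $E$ be a set of at most two indices. The span of all the $\bar u(Y-Y')$ is already spanned by those for which $Y$ and $Y'$ belong to moderate indices outside $E$.
\end{lem}
\begin{proof}
Let $N_1\supset\Pi N$ be the inverse image in $N$ of the smaller span. It is stable under $G_K$, so it is a lattice. After a translation, $\bar u$ vanishes at one letter of a moderate index outside $E$. Then $u^\delta$ takes values in $N_1$, and $u_w\in N_1$ for all $w$ above such indices.

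Since $\Pi N_1\supset\Pi^2N$, the map $u^\delta$ induces a homomorphism $G_L\to N_1/\Pi N_1$. On the decomposition group of $w$ it is $\gamma\mapsto(1-\rho_\delta(\gamma))u_w$, which vanishes if $u_w\in N_1$. As $\delta$ is generic, the homomorphism is unramified at every $w$ above $S(\delta)$. This means that $\Pi u_w\in\Pi N_1$, so $u_w\in N_1$.
\end{proof}

\subsection{The reciprocity law}
Let $a,b:\CF_\fl\to V^m$ be crossed homomorphisms for $\rho_\delta$. Let $\CF_\fl$ act on $\BQ_p(1)\oplus V^m$ by
\begin{equation}\label{heis}
f(c,z)=\bigl(\chi_\cyc(f)c+\langle\rho_\delta(f)z,b(f)\rangle,\ \rho_\delta(f)z\bigr).
\end{equation}
Lift $a$ to a crossed homomorphism $\tilde a$ into this module, and let $\{a,b\}_\fl$ be the first coordinate of $\tilde a(r_\fl)$. By (\ref{fox}) it does not depend on the lift. It is bilinear, and it lies in $\langle N,N'\rangle$ if $a$ and $b$ take values in lattices $N$ and $N'$. On cocycles of $G_\fl$ it is a unit multiple of the Tate pairing. Finally,
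\begin{equation}\label{cob}
\{a,b\}_\fl=\langle a(r_\fl),b_0\rangle\qquad\text{if }b(f)=(1-\rho_\delta(f))b_0,
\end{equation}
because the map $(c,z)\mapsto c-\langle z,b_0\rangle$ is then equivariant.

\begin{lem}\label{recip}
If $u$ is a vector in $N$ and $v$ is a $k$-cocycle in $N'$ for $\delta$, then
\[\sum_\fp\{u^\delta,v^\delta\}_\fp+\sum_{\fl\in S(\delta)}\langle u^\delta(r_\fl),v_\fl\rangle\in\langle N,\Pi^{k-1}N'\rangle.\]
\end{lem}
\begin{proof}
Let $\CF$ act by (\ref{heis}) with $b=v^\delta$, lift $u^\delta$, and evaluate on (\ref{product}). This shows that $\sum_{\fl\in S}\{u^\delta,v^\delta\}_\fl$ is a sum of terms $-\langle u^\delta(r_\fl),v^\delta(r_{\fl'})\rangle$, each lying in $\langle N,\Pi^kN'\rangle$. The primes outside $S_0$ and $S(\delta)$ contribute zero. For $\fl\in S(\delta)$, by (\ref{tame}), $v^\delta(f)\equiv(1-\rho_\delta(f))v_\fl$ modulo $\Pi^{k-1}N'$ on $\CF_\fl$. Now use (\ref{cob}).
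\end{proof}

\subsection{The main estimate}
Let $k\geq 5$, let $\CC$ be a cell of level $k$, and fix $\delta_*\in\CC$. Let $u$ and $v$ be $3$-cocycles on $\CC$, in lattices $N$ and $N'$ with $\langle\Pi^{k+1}N,N'\rangle\subset\BZ_p$. Then
\[(a\mid b)=\langle\Pi^ka,b\rangle\bmod\BZ_p\]
is a $\Gamma_0$-invariant pairing of $N/\Pi N$ with $N'/\Pi N'$, with values in $p^{-1}\BZ_p/\BZ_p$. For $\delta\in\CC$ define an element of the same group by
\begin{equation}\label{lambda}
\lambda_{u,v}(\delta)=\sum_\fp\{u^\delta-u^{\delta_*},v^{\delta_*}\}_\fp+\sum_\fl\langle u^\delta(r_\fl)-u^{\delta_*}(r_\fl),v_\fl\rangle,
\end{equation}
where $\fl$ runs over the identified sets $S(\delta)$ and $S(\delta_*)$. For differences of letters $\alpha,\beta$ put
\[\Omega(\alpha,\beta)=(\bar u(\alpha)\mid\bar v(\beta))+(-1)^k(\bar u(\beta)\mid\bar v(\alpha)).\]

\begin{prop}\label{estimate}
Suppose that $\CC$ contains a generic element, that $\Omega\neq 0$, and that
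\begin{equation}\label{weight}
\Omega(\gamma\alpha,\gamma\beta)=\theta(\gamma)^{1-k}\,\Omega(\alpha,\beta)\qquad\text{for all }\gamma\in\Gamma.
\end{equation}
Then $\bigl|\BE\,\mathbf 1_\CC(\delta)\,e(\lambda_{u,v}(\delta))\bigr|\leq\exp(-\nu^4)$.
\end{prop}

The proof occupies the next two subsections. Apply Lemma \ref{spread} twice to the vector $(u,v)$ in $N\oplus N'$. It gives letters $Y_1,\dots,Y_4$, of four distinct moderate indices, such that
\[\Omega(\alpha,\beta)\neq 0\qquad\text{for }\alpha=Y_2-Y_1,\quad\beta=Y_4-Y_3.\]
Choose letters $Y_5,\dots,Y_{k-1}$ of further distinct moderate indices. Let $I'$ be the set of these $k-1$ indices, and let $I=I'\cup\{q\}$ with $q$ as in (B2). We fix the $\ell_i$ with $i\notin I$, and estimate the average over the remaining $k$ variables.

\subsection{Magnus expansions}
Let $\CA$ be the free associative $\BF_p$-algebra on the letters of the indices in $I$, modulo the words in which some index occurs twice. Let $\CA_k$ be its part of top degree $k$. Define a homomorphism
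\[\sm_\delta:\CF\longrightarrow\CA^\times\rtimes\Gamma_0\]
by sending $\tau_\fl$ to $1+Y_\fl$ if $\fl\mid\ell_i$ with $i\in I$, and every other basis element to its image in $\Gamma_0$. Write $\sm_\delta(f)=\bigl(\sum_Wc_W(f)W\bigr)\bar f$, where $W$ runs over words and $\bar f\in\Gamma_0$. For fixed $f$, the coefficient $c_W(f)$ depends only on the $\ell_i$ whose indices occur in $W$.

We decompose the matrix $B(\delta)$ in the same way. In (\ref{affine}), freeze the $\rho_\delta(x)$ at their values on $\CC$. For $\fl\mid\ell_i$ with $i\in I$, the element $\tau_\fl$ acts as the identity plus the map $z\mapsto\Pi(z-u_\fl)$. Expand in these maps, and collect the terms according to the set $U\subset I$ of indices which occur. On $\CC$ this gives
\[B(\delta)=\sum_{U\subset I}B_U,\qquad B_U\equiv 0\pmod{\Pi^{\#U}}.\]
The matrix $B_U$ depends only on the $\ell_i$ with $i\in U$. This is true also for the row of $r_\fl$ with $\fl\mid\ell_i$, because that row of $B_U$ is zero unless $i\in U$.

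The part of $u^\delta(f)$ belonging to $U=I$ is
\begin{equation}\label{top}
\Pi^k\sum_{W=X_1\cdots X_k}c_W(f)\bigl(\bar f\cdot 0-\bar u(X_k)\bigr)\pmod{\Pi^{k+1}N}.
\end{equation}
To see this, we may assume by continuity that $f$ is a finite word. Write it as a product of conjugates of the $\tau_\fl^{\pm1}$, with $\fl\mid\ell_i$ and $i\in I$, by words in the other generators, followed by one more such word. Modulo $\Pi^2$, a conjugate belonging to the letter $Y$ acts as $z\mapsto z\pm\Pi(z-\bar u(Y))$, and its image under $\sm_\delta$ is $1\pm Y$. Multiplying out gives (\ref{top}).

We call the following functions the \emph{lower data}:
\begin{itemize}
\item[(a)] the $\chi_{\ell_i}(x)$ and the $\chi_{\ell_i}|_{G_\fp}$, for $i\in I$;
\item[(b)] the $B_U$ modulo $\Pi^{k+1}$, for $U\neq I$;
\item[(c)] the $c_W(f)$, for $f$ a generator of some $\CF_\fp$ and $W$ of length less than $k$;
\item[(d)] the $c_W(\sigma_\fl)$, for $\fl\mid\ell_i$, $i\in I$, and $W$ of length less than $k-1$ with no letter of index $i$.
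\end{itemize}
Each of these functions omits at least one of the $k$ variables. Together they take $\exp(O(\nu^2))$ values, and they determine whether $\delta\in\CC$.

Define a $\Gamma_0$-invariant linear form on $\CA_k$ by
\[\Theta(X_1\cdots X_k)=\sum_{i\in\BZ/k\BZ}\bigl(\bar u(X_{i-1})-\bar u(X_i)\mid\bar v(X_i)\bigr).\]
For an element of $\CA$, let $[\ \cdot\ ]_{I'}$ denote its component on the words with index set $I'$.

\begin{lem}\label{cyclic}
On $\CC$, the difference between $\lambda_{u,v}(\delta)$ and
\[\Phi(\delta)=\sum_{\fq\mid\ell_q}\Theta\bigl([\sm_\delta(\sigma_\fq)]_{I'}\,Y_\fq\bigr)\]
is a function of the lower data.
\end{lem}
\begin{proof}
Let $\delta,\delta'\in\CC$ have the same lower data. By (c), on $\CF_\fp$ we have $\sm_{\delta'}(f)=(1+\epsilon(f))\sm_\delta(f)$ for a crossed homomorphism $\epsilon:\CF_\fp\to\CA_k$.

Let $\fl\mid\ell_i$ with $i\in I$, and write $\sm_\delta(\sigma_\fl)=s\bar\sigma_\fl$. Since $\bar\sigma_\fl$ fixes $Y_\fl$, we have $\sm_\delta(r_\fl)=1+sY_\fl s^{-1}-Y_\fl$. By (d), on passing to $\delta'$ and the corresponding prime, this element changes by
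\[\epsilon(r_\fl)=z_\fl Y_\fl-Y_\fl z_\fl,\]
where $z_\fl$ is the change in the component of $s$ with index set $I\setminus\{i\}$. For the other $\fl\nmid S_0$ we have $\sm_\delta(r_\fl)=1$, and we put $\epsilon(r_\fl)=0$. The product formula (\ref{product}) gives
\begin{equation}\label{sumzero}
\sum_\fp\epsilon(r_\fp)+\sum_\fl\epsilon(r_\fl)=0,
\end{equation}
provided that the nontrivial factors occur in the same order for $\delta$ and $\delta'$. We ensure this by ordering the primes above the $P_i$ in Proposition \ref{presentation} first by index and then by label.

For a word $W=X_1\cdots X_k$, let $Q(W)$ be its letter of index $q$. Define linear maps on $\CA_k$ by
\[u_*(W)=\bar u(Q(W))-\bar u(X_k),\qquad v_*(W)=\bigl(u_*(W)\mid\bar v(Q(W))\bigr).\]
For each of the elements $\epsilon$ above, $1+\epsilon$ lies in the group generated by the $1+Y$. In the commutative quotient of $\CA$, the elements of that group are determined by their linear terms. So $\epsilon$ maps to zero in that quotient. It now follows from (b) and (\ref{top}) that
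\[u^{\delta'}(f)-u^\delta(f)\equiv\Pi^ku_*(\epsilon(f))\pmod{\Pi^{k+1}N}\]
for $f\in\CF_\fp$, and likewise for corresponding relators $r_\fl$.

The map $W\mapsto(v_*(W),\Pi^ku_*(W))$ is equivariant for the action (\ref{heis}) on $p^{-1}\BZ_p/\BZ_p\oplus\Pi^kN/\Pi^{k+1}N$, with $b=v^{\delta_*}$. Composing it with $\epsilon$ gives a lift with which to compute the local pairing. Hence
\[\{u^{\delta'}-u^\delta,v^{\delta_*}\}_\fp\equiv v_*(\epsilon(r_\fp))\pmod{\BZ_p}.\]
Together with (\ref{sumzero}) this yields
\[\lambda_{u,v}(\delta')-\lambda_{u,v}(\delta)=\sum_\fl\Bigl(\bigl(u_*(\epsilon(r_\fl))\mid\bar v(Y_\fl)\bigr)-v_*(\epsilon(r_\fl))\Bigr)=\vartheta(\CT),\]
where $\CT=\sum_\fl z_\fl Y_\fl$ and $\vartheta$ is the $\Gamma_0$-invariant linear form
\[\vartheta(W)=\bigl(\bar u(X_{k-1})-\bar u(X_k)\mid\bar v(X_k)-\bar v(Q(W))\bigr).\]

Pass to the $\Gamma_0$-coinvariants of $\CA_k$. There $\epsilon(r_\fp)=0$, since $r_\fp$ lies in the Frattini subgroup of $\CF_\fp$. So (\ref{sumzero}) says that $\CT$ is invariant under cyclic rotation of words. It is therefore the sum of the $k$ rotations of its part $\CT_q=\sum_\fq z_\fq Y_\fq$. The sum of $\vartheta$ over the rotations of a word is $\Theta$, because the terms in $\bar v(Q(W))$ telescope. Thus $\vartheta(\CT)=\Theta(\CT_q)=\Phi(\delta')-\Phi(\delta)$.
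\end{proof}

Consider the Lie elements
\[Z_1=[Y_{k-1},[\,\cdots[Y_5,[Y_1,Y_2]]\cdots]],\qquad Z_2=[Y_3,Y_4],\qquad Z=[Z_1,Z_2]\]
of $\CA$, with $Z_1=[Y_1,Y_2]$ if $k=5$.

\begin{lem}\label{tree}
For every $\gamma\in\Gamma$ and every letter $Q$ of index $q$, we have $\Theta(\gamma(Z)\,Q)=-\Omega(\gamma\alpha,\gamma\beta)$.
\end{lem}
\begin{proof}
The computation is the same for all $\gamma$, so take $\gamma=1$. The coefficients of $Z_1$ have sum zero, and so do those of $Z_2$. Hence the only term of $\Theta(Z_1Z_2Q)$ which survives is the one pairing the last letter of $Z_1$ with the first letter of $Z_2$. The same holds for $Z_2Z_1Q$. Summed with their coefficients, the last letters of $Z_1$ and $Z_2$ give $\alpha$ and $\beta$, and the first letters give $(-1)^k\alpha$ and $-\beta$. The formula follows.
\end{proof}

\subsection{Proof of the main estimate}
The indicator function of a fibre of the lower data is a product $\prod_{i\in I}b_i$ of indicator functions, with $b_i$ independent of $\ell_i$. We put into $b_q$ all the conditions which do not involve $\ell_q$. By Lemma \ref{cyclic}, it suffices to show that
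\begin{equation}\label{goal}
\Bigl|\BE\,e(\Phi)\prod_{i\in I}b_i\Bigr|^{2^{k-1}}\ll\exp(-\nu^5).
\end{equation}

Let $Q_1,\dots,Q_{p-1}$ be the chosen letters of index $q$, and let $\gamma_1,\dots,\gamma_{p-1}$ be the corresponding elements of $\CY_q=\Gamma$. Let $\CF_L$ be the kernel of $\CF\to\Gamma_0$. For $\mathbf s=(s_a)\in\CF_L^{p-1}$ put
\[\Phi_{\mathbf s}=\sum_a\Theta\bigl([\sm_\delta(s_a)]_{I'}\,Q_a\bigr).\]
This is a function of $\boldsymbol\ell=(\ell_i)_{i\in I'}$. For fixed $\ell_q$ we have $\Phi=\Phi_{\mathbf s}$ with $\mathbf s=(\sigma_\fq)$. Define
\[\mathcal U(\mathbf s)=\BE_{\boldsymbol\ell^0,\boldsymbol\ell^1}\prod_{\varepsilon\in\{0,1\}^{I'}}b_q(\boldsymbol\ell^\varepsilon)\,e\bigl((-1)^{k-1-|\varepsilon|}\Phi_{\mathbf s}(\boldsymbol\ell^\varepsilon)\bigr),\qquad\boldsymbol\ell^\varepsilon=(\ell_i^{\varepsilon_i})_{i\in I'}.\]
This is a power of the box norm of $b_q\,e(\Phi_{\mathbf s})$. It is nonnegative. By $k-1$ applications of the Cauchy--Schwarz inequality, it bounds
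\[\Bigl|\BE_{\boldsymbol\ell}\,b_q\,e(\Phi_{\mathbf s})\prod_{i\in I'}b_i'\Bigr|^{2^{k-1}}\]
for any functions $b_i'$ of modulus at most one which are independent of $\ell_i$.

If we conjugate the $s_a$ by elements $h_a\in\CF_L$, then $\Phi_{\mathbf s}$ changes by a function of boundedly many coefficients $c_W(s_a)$ and $c_W(h_a)$, each of which omits an index of $I'$. We may fix their values and absorb these conditions into the $b_i'$. So, at the cost of a constant, we may replace $\mathcal U(\mathbf s)$ by its average $\mathcal U^*(\mathbf s)$ over all such conjugates.

For a prime $\fQ$ of $L$ above $\ell_q$, let $\mathbf s(\fQ)$ consist of lifts of Frobenius elements at the primes $\gamma_a\fQ$. For the prime fixed in \S\ref{pres} we take $(\sigma_\fq)$. By H\"older's inequality and positivity, the left side of (\ref{goal}) is
\begin{equation}\label{boxnorm}
\ll\BE_{\ell_q}\sum_{\fQ\mid\ell_q}\mathcal U^*(\mathbf s(\fQ)).
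\end{equation}

We now fix $\boldsymbol\ell^0$ and $\boldsymbol\ell^1$, and average over $\ell_q$ first. We may assume that $b_q(\boldsymbol\ell^\varepsilon)=1$ for all $\varepsilon$. With an error $O(y_0^{-1/2})$, we may also assume that $\ell_i^0\neq\ell_i^1$ for all $i$. Define $\sm:\CF\to\CA^\times\rtimes\Gamma_0$ by
\[\sm(\tau_\fl)=1+Y_\fl\quad(\fl\mid\ell_i^1),\qquad\sm(\tau_\fl)=1-Y_\fl\quad(\fl\mid\ell_i^0)\]
for $i\in I'$, the other basis elements going to their images in $\Gamma_0$. The coefficient of a word $W$ in $\sm(f)$ is the iterated difference of $c_W(f)$ in the variables occurring in $W$.

The data (c) and (d) which do not involve $\ell_q$ are constant on the cube $\{\boldsymbol\ell^\varepsilon\}$. By (c), $\sm$ maps each $\CF_\fp$ into $\Gamma_0$, so it kills $r_\fp$. By (d), if $\fl\mid\ell_i^0\ell_i^1$ then $\sm(\sigma_\fl)$ is congruent to $\bar\sigma_\fl$ modulo the letters of index $i$, so $\sm$ kills $r_\fl$. It clearly kills the other relators. Hence $\sm$ is a representation of $G$.

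Let $M$ be the Galois closure over $\BQ$ of the compositum of $L_1$ with the field of $\sm$. Outside $S_0$ it ramifies only at $2k-2$ primes of moderate indices, so Lemma \ref{cheb} applies to $M$ and the index $q$. Lift the $\gamma_a$ to $\Gal(M/\BQ)$. Up to a constant factor and an error $O(\exp(-\nu^5))$, the contribution of our cube to (\ref{boxnorm}) is the mean over $\sigma\in\Gal(M/L_1)$ of
\[\varphi(\sigma)=\BE_{h_1,\dots,h_{p-1}\in\Gal(M/L)}\ e\Bigl(\sum_a\Theta\bigl([\sm(h_a\gamma_a\sigma\gamma_a^{-1}h_a^{-1})]_{I'}\,Q_a\bigr)\Bigr).\]

Regard $Y_1,\dots,Y_{k-1}$ as primes of $L$ above the $\ell_i^1$. Above each, choose an inertia element on which $\chi_{\ell_i^1}$ takes the value $\omega$. Let $z\in\Gal(M/L_1)$ be the group commutator of these elements, bracketed as in $Z$. Conjugation by $\gamma$ moves the inertia groups and raises the normalized generators to the power $\theta(\gamma)$. Therefore
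\[\sm(h_a\gamma_az\gamma_a^{-1}h_a^{-1})=1+\theta(\gamma_a)^{k-1}\gamma_a(Z).\]
By Lemma \ref{tree} and (\ref{weight}),
\[\varphi(z\sigma)=e\bigl(-(p-1)\Omega(\alpha,\beta)\bigr)\,\varphi(\sigma).\]
Since $\Omega(\alpha,\beta)\neq 0$, the mean of $\varphi$ is zero. This proves (\ref{goal}) and Proposition \ref{estimate}.\qed

\section{Selmer Groups}

We call a cell \emph{good} if it contains a generic element and has probability at least $\exp(-\nu^3)$. For fixed $k$, Lemma \ref{generic} and the bound on the number of cells show that, with probability $1-o(1)$, all the cells of level at most $k$ containing $\delta$ are good. On a good cell, Proposition \ref{estimate} bounds the conditional mean of $e(\lambda_{u,v})$ by $\exp(-\nu^3)$.

\subsection{Locally trivial classes}
Fix $j$ and write $T=T_j$. A $k$-cocycle $v$ in $T$ is \emph{$k$-strict} if for every $\fp$ there is $b_\fp\in V_j$ such that
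\begin{equation}\label{strict}
v^\delta(f)\equiv(1-\rho_\delta(f))b_\fp\pmod{\Pi^kT}\qquad\text{for all }f\in\CF_\fp.
\end{equation}
This condition depends only on the cell of level $k$.

\begin{prop}\label{vanish}
For every $\varepsilon>0$ there is $k_1$ such that, for large $H$, the following holds with probability at least $1-\varepsilon$: every normalized $k_1$-strict vector in $T$ is divisible by $\Pi$.
\end{prop}
\begin{proof}
Let $\CV_k$ be the space of the functions $\bar u$, modulo constants, where $u$ runs over the $k$-cocycles in $T$. A normalized $u$ is determined modulo $\Pi$ by its class in $\CV_k$, since $u_x\equiv\bar u(\bar xY_{\fl_0})$. In particular $\dim\CV_k=O(\nu)$. The normalized cocycles span a space of dimension at least $g$ over $\CO[1/p]$, because $\dim\Lambda_j(\delta)=g$. Hence
\begin{equation}\label{two}
\dim\bigcap_k\CV_k\geq g\geq 2.
\end{equation}

Conjugation of cocycles by $G_\BQ$ shows that $\CV_k$ is stable under the action of $\Gamma$ on letters, and so is the subspace coming from $k$-strict vectors. The subgroup $\Gamma_0$ acts trivially. So these spaces are sums of eigenspaces, where we say that $\bar u$ has \emph{weight} $a$ if $\bar u(\gamma\alpha)=\theta(\gamma)^a\bar u(\alpha)$. It suffices to fix $a$ and to bound the probability that some $k_1$-strict $v$ has $\bar v$ nonconstant of weight $a$.

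Suppose $v$ is $k_1$-strict and $k\leq k_1-2$. By Lemma \ref{recip} and (\ref{cob}), every $k$-cocycle $u$ in $T$ satisfies
\begin{equation}\label{test}
\sum_\fp\langle u^\delta(r_\fp),\Pi^{-k-1}b_\fp\rangle+\sum_{\fl\in S(\delta)}\langle u^\delta(r_\fl),\Pi^{-k-1}v_\fl\rangle\equiv 0\pmod{\BZ_p}.
\end{equation}
We call this the \emph{test at level $k$}. It depends only on $v$ and the $b_\fp$ modulo $\Pi T$.

Choose $k_0\in[5,p+3]$ with $2a\equiv 1-k_0\pmod{p-1}$. Condition on a good cell of level $k_0$, and let $D$ be the dimension of the weight $a$ part of $\CV_{k_0}$. A \emph{candidate} is a pair $(v,(b_\fp))$, taken modulo $\Pi T$, in which $v$ is a normalized $k_0$-cocycle with $\bar v$ nonconstant of weight $a$, and the congruence (\ref{strict}) holds modulo $\Pi T$. The groups $\RH^0(G_\fp,V_{j,\delta}/\Pi T)$ have bounded order, so there are $O(p^D)$ candidates.

Fix a candidate and a level $k\geq k_0$. By (\ref{cob}), on a cell of level $k$ the left side of (\ref{test}) equals $\lambda_{u,\Pi^{-k-1}v}(\delta)$ plus a constant. In particular the outcome of the test depends only on the cell of level $k+1$. If $\bar u$ has weight $1-k-a$ and is not proportional to $\bar v$ in $\CV_{k_0}$, then $\Omega\neq 0$ and (\ref{weight}) holds. So Proposition \ref{estimate} applies on good cells.

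At level $k_0$, take $D-1$ vectors $u$ whose classes complete $\bar v$ to a basis of the weight $a$ part, and apply the proposition to their nontrivial combinations. The candidate passes this test with probability at most $p^{1-D}+\exp(-\nu^3)$.

Call a level $k>k_0$ \emph{active} if $\CV_k$ contains an element of weight $1-k-a$ not proportional to $\bar v$. This depends only on the cell of level $k$. On a good cell of an active level, the test is passed with conditional probability at most $1/2$. By (\ref{two}), any $p-1$ consecutive levels include an active one. Take $k_1=(n_1+1)(p-1)+6$, and condition successively on the first $n_1$ active levels. The probability that all the cells are good and that the candidate passes all the tests is at most
\[\bigl(p^{1-D}+\exp(-\nu^3)\bigr)2^{-n_1}.\]
Summing over the candidates gives $O(2^{-n_1})$, with a constant independent of $n_1$. Now take $n_1$ large.
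\end{proof}

\subsection{The position of the global Lagrangians}
Fix a class of $\BQ_p^\times/\BQ_p^{\times p}$. Let $\mathcal L$ be the product over $j$ of the compact $p$-adic manifolds of Lagrangians in $\CH_j$. For $\delta$ in the class, put $\Lambda(\delta)=(\Lambda_j(\delta))_j\in\mathcal L$.

\begin{thm}\label{lagr}
Let $\CZ\subset\mathcal L$ be closed and of measure zero. For almost all $\delta$ in the class, the maps $\loc:\RH^1_j(\delta)\to\CH_j$ are injective and $\Lambda(\delta)\notin\CZ$.
\end{thm}
\begin{proof}
Given $\varepsilon>0$, choose $k_1$ as in Proposition \ref{vanish}, for all $j$ at once. We condition on a cell $\CC_0$ of level $k_2\geq k_1$ which lies in the given class and on which the conclusion of that proposition holds. In this proof implied constants depend only on $p$ and $k_1$, and $k_2$ is large in terms of them. Put $\eta=|\Pi|<1$, and give vectors the supremum norm.

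\smallskip\noindent{\bf Step 1: a chart.} Let $\Psi_\delta(u)$ consist of the $u^\delta(r_\fl)$ for $\fl\in S(\delta)$ and of the classes of the $u^\delta|_{\CF_\fp}$ modulo coboundaries. After scaling, Proposition \ref{vanish} says that
\begin{equation}\label{norm}
\|u\|\ll\|\Psi_\delta(u)\|\leq\|u\|
\end{equation}
for all normalized vectors $u$. On a cell of level $k$, the operator $\Psi_\delta$ varies by at most $\eta^k$. We represent a class of $\RH^1_j(\delta)$ by the normalized vector of its restriction to $G_K$. The local cohomology vanishes away from $p$, so (\ref{norm}) gives $\|u\|\asymp\|\loc u\|$. In particular $\loc$ is injective.

Let $\delta_*,\delta\in\CC_0$, and let $u$ and $v'$ represent classes for $\delta_*$ and $\delta$ respectively. Write $(\ ,\ )$ for the unit multiple of the Tate pairing given by $\{\ ,\ \}_\fp$ at the prime above $p$. Lemma \ref{recip} gives
\begin{equation}\label{compare}
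-(\loc u,\loc v')=\sum_\fp\{u^\delta-u^{\delta_*},v'^{\,\delta}\}_\fp+\sum_\fl\langle u^\delta(r_\fl)-u^{\delta_*}(r_\fl),v'_\fl\rangle.
\end{equation}
If $\delta$ and $\delta_*$ lie in one cell of level $k\geq k_2$, the right side is $O(\eta^k\|u\|\|v'\|)$. So the Lagrangians $\Lambda(\delta)$ and $\Lambda(\delta_*)$ are at distance $O(\eta^k)$.

Fix $\delta_0\in\CC_0$ and put $\Lambda_j^0=\Lambda_j(\delta_0)$. By compactness we can choose Lagrangian complements $\Lambda_j'$ with bounded projections. For $\delta\in\CC_0$, each $\Lambda_j(\delta)$ is the graph of a map $a_\delta:\Lambda^0_j\to\Lambda_j'$. We regard $a_\delta$ as the alternating form $(a_\delta x,x')$, an element of
\[\CE=\bigoplus_j\textstyle\bigwedge^2(\Lambda_j^0)^*.\]
Let $u_\delta(x)$ be the normalized cocycle with localization $x+a_\delta x$. For $u=u_{\delta_*}(x)$ and $v'=u_\delta(x')$, the left side of (\ref{compare}) is $(a_\delta-a_{\delta_*})(x,x')$. On a cell of level $k$, (\ref{norm}) gives
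\begin{equation}\label{close}
\|u_\delta(x)-u_{\delta_*}(x)\|\ll\eta^k\|x\|.
\end{equation}

\smallskip\noindent{\bf Step 2: a chain of lattices.} Let $\CP_k\subset\CE$ be the $\BZ_p$-span of the forms
\[(x,x')\longmapsto\langle t\,u_\delta(x)_c,u_\delta(x')_{c'}\rangle-\langle t\,u_\delta(x')_c,u_\delta(x)_{c'}\rangle,\]
where $t\in\Pi^kR$ and $c,c'$ run over the coordinates. We claim that $\CP_k$ lies between two balls of radius $\asymp\eta^k$. One inclusion is clear.

For the other, let $\mathbf e_j$ generate $T_j$. The localization of a vector is a bounded $\CO$-linear function of its coordinates, and $\CH_j\otimes_{\BZ_p}\CO$ is the local cohomology over $K$. So for every sufficiently small linear form $f$ on $\Lambda_j^0$, the map $x\mapsto f(x)\mathbf e_j$ is an $\CO$-combination of the coordinates of $u_\delta(x)$. By Lemma \ref{order} there is $t\in\Pi^kR$, supported on the $j$-th factor, with $|\langle t\mathbf e_j,\mathbf e_j\rangle|\gg\eta^k$. Then $\CP_k$ contains $\langle t\mathbf e_j,\mathbf e_j\rangle\,f\wedge f'$ for all small $f,f'$, which proves the claim.

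By the claim and (\ref{close}), a change of $\delta\in\CC_0$ alters the generators by elements of $p\CP_k$. Hence $\CP_k$ is independent of $\delta\in\CC_0$.

\smallskip\noindent{\bf Step 3: one digit.} Let $\CC\subset\CC_0$ be a cell of level $k\geq k_2$, and let $\delta_*\in\CC$. We show that $a_\delta-a_{\delta_*}\in\CP_k$ on $\CC$, and that this difference is asymptotically equidistributed in $\CP_k/\CP_{k+1}$ if $\CC$ is good.

Let $\xi\in\CE^*$ satisfy $\xi(\CP_{k+1})\subset\BZ_p$. Write $\xi=\sum_hx_h\wedge x_h'$ with boundedly many terms and $\|x_h\|\|x'_h\|\ll\eta^{-k}$. Form the cocycles
\[u=\bigl(u_{\delta_*}(x_h),\,u_{\delta_*}(x_h')\bigr)_h,\qquad v=\bigl(u_{\delta_*}(x_h'),\,-u_{\delta_*}(x_h)\bigr)_h\]
in a power of $V$, and let $N$ and $N'$ be the lattices generated by their coordinates. By construction,
\begin{equation}\label{dual}
\langle\Pi^iN,N'\rangle=\xi(\CP_i)\qquad\text{for all }i.
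\end{equation}
Define $v'$ like $v$, with $\delta$ in place of $\delta_*$, and apply (\ref{compare}). By (\ref{close}), replacing $v'$ and $v'^{\,\delta}$ by $v$ and $v^{\delta_*}$ on the right costs $O(\eta^{2k}\eta^{-k})$, and this error lies in $\BZ_p$. Hence
\[2\,\xi(a_\delta-a_{\delta_*})\equiv\lambda_{u,v}(\delta)\pmod{\BZ_p}.\]
If $\xi(\CP_k)\subset\BZ_p$, the right side vanishes by (\ref{dual}). This proves the first assertion.

Otherwise the pairing $(\ \mid\ )$ is nonzero. Since $\langle\ ,\ \rangle$ is alternating and $\ov\Pi\equiv-\Pi\pmod{\Pi^2}$, the shape of $u$ and $v$ gives
\[(\bar u(\beta)\mid\bar v(\alpha))=(-1)^k(\bar u(\alpha)\mid\bar v(\beta)).\]
So $\Omega(\alpha,\beta)=2(\bar u(\alpha)\mid\bar v(\beta))$. As $u$ and $v$ are normalized, the $\bar u(\alpha)$ span $N/\Pi N$ and the $\bar v(\beta)$ span $N'/\Pi N'$. Thus $\Omega\neq 0$.

Both affine actions extend to $G_\BQ$. Therefore $\bar u(\gamma\alpha)=\rho_{\delta_*}(\gamma)\bar u(\alpha)$ for $\gamma\in G_\BQ$, and likewise for $v$. Since $\gamma(\Pi)\equiv\theta(\gamma)\Pi\pmod{\Pi^2}$ and the Weil pairing has multiplier $\chi_\cyc$, this gives (\ref{weight}). So Proposition \ref{estimate} applies to every nontrivial character of $\CP_k/\CP_{k+1}$, and the second assertion follows.

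\smallskip\noindent{\bf Step 4: conclusion.} Fix $k_3>k_2$, and discard the $\delta$ having a cell of level at most $k_3$ which is not good. By Step 3, $a_\delta$ lies in $\CP_{k_2}$, and it lies in any given coset of $\CP_{k_3}$ with conditional probability at most $2/[\CP_{k_2}:\CP_{k_3}]$. By Step 2, the conditional probability that $\Lambda(\delta)\in\CZ$ is at most a constant, depending on $k_1$ and $k_2$, times the measure of the $O(\eta^{k_3})$-neighbourhood of $\CZ$. Since $\CZ$ is closed and of measure zero, this is less than $\varepsilon$ for large $k_3$.

The exceptional $\delta$ therefore have probability $O(\varepsilon)$ in every typical box, with a constant depending only on $p$. Lemma \ref{boxes} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lines}]
Let $\CZ_1\subset\mathcal L$ be the set where $\dim(\Lambda_j\cap\ft_j)\geq 2$ for some $j$. It is a closed subvariety containing no component of $\mathcal L$, so it has measure zero. Theorem \ref{lagr} for $\CZ_1$ gives the first assertion.

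Let $\CZ_2$ be the set of $(\Lambda_j)$ for which some point $(l_j)\in Z$ has $l_j\subset\Lambda_j$ for all $j\in\CJ$. It is closed, since $Z$ is compact. The locus where $\dim(\Lambda_j\cap\ft_j)=1$ is open. On it the map $\Lambda_j\mapsto\Lambda_j\cap\ft_j\in\BP(\ft_j)$ is a submersion, because it is equivariant under $\mathrm{GL}(\ft_j)$, which is transitive on the target. So $\CZ_2\setminus\CZ_1$ has measure zero. Apply Theorem \ref{lagr} to $\CZ_1\cup\CZ_2$.
\end{proof}

\section{Points of Low Degree}

Let $A=\prod_jA_{j,1}^{m_j}$, and let $W\subset A$ be a $\mu_p$-stable closed subvariety over $\BQ$. For a nonempty set $\CJ$, let $\mathcal K_\CJ\subset\bigoplus_j\ft_j^{m_j}$ be the set of elements whose components in $\ft_j$ span a line if $j\in\CJ$, and vanish if $j\notin\CJ$.

\begin{prop}\label{chabauty}
Suppose that $W_\delta(\BQ)$ contains a point of infinite order for a set of $\delta$ of positive upper density. Then for some $\delta$ and some nonempty $\CJ$, the set $W_\delta(\BQ_p)$ contains an analytic manifold $U$ of dimension $(g-1)\#\CJ$ with $\log U\subset\mathcal K_\CJ$.
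\end{prop}
\begin{proof}
We may fix the class of $\delta$ in $\BQ_p^\times/\BQ_p^{\times p}$, and with it the set $W_\delta(\BQ_p)$. Put
\[\Sigma_\CJ=W_\delta(\BQ_p)\cap\log^{-1}\mathcal K_\CJ.\]
This set and its image in $\prod_{j\in\CJ}\BP(\ft_j)$ are subanalytic. We use three facts from \cite[\S 3]{DD}. A subanalytic set is a finite union of analytic manifolds. Its dimension does not increase under subanalytic maps. Its closure is subanalytic of the same dimension.

If the conclusion fails, the closure $Z_\CJ$ of the image of $\Sigma_\CJ$ therefore has measure zero for every $\CJ$. By the first part of Theorem \ref{lines}, for almost all $\delta$ a point of infinite order in $W_\delta(\BQ)$ lies in some $\Sigma_\CJ$, and its image in $Z_\CJ$ is $(\mathrm S_j(\delta))_{j\in\CJ}$. By the second part, this happens only for a set of $\delta$ of density zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{subvar}]
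Apply Proposition \ref{chabauty} with $A=A_{j,1}$. Since $\dim W\leq g-2$, the set $W_\delta(\BQ)$ consists of torsion points for almost all $\delta$, and Lemma \ref{torsion} gives the first assertion.

For the second, take for $W$ the image of the $(g-2)$-th symmetric power of the curve, with base point $x=\infty$. Then the class of an effective rational divisor of degree at most $g-2$ is fixed by $\mu_p$, so its linear system contains a $\mu_p$-invariant divisor. That divisor has degree less than $p$, and hence is supported on the three fixed points.
\end{proof}

For the Fermat curve itself we need a lemma on sums of subvarieties; compare \cite{Deb}.

\begin{lem}\label{sum}
Let $Z$ be an irreducible subvariety of positive dimension in a complex abelian variety $A'$ with $\dim A'\leq 2\dim Z$. Then $Z+Z$ contains a translate of a nonzero abelian subvariety.
\end{lem}
\begin{proof}
If $\dim(Z+Z)=2\dim Z$, then $Z+Z=A'$. Otherwise, for general $z\in Z+Z$ the set $Z\cap(z-Z)$ has a component $F$ of positive dimension such that
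\[\mathrm T_xF\subset\mathrm T_xZ\subset\mathrm T_z(Z+Z)\]
for general $x\in F$. So the Lie algebra of the abelian subvariety generated by $F-F$ lies in $\mathrm T_z(Z+Z)$. There are only countably many abelian subvarieties, so one of them occurs for a Zariski dense set of $z$. That one stabilizes $Z+Z$.
\end{proof}

We also use two published results. The first is the theorem of Ax \cite{Ax}, in the form \cite[Theorem 3.8]{Kir}. Let $P$ be a formal immersion in $n$ variables into an abelian variety $A'$ over an algebraically closed field of characteristic zero, with $P(0)=0$ and with image in no proper algebraic subgroup. Then the coordinates of $P$ and $\log P$ generate a field of transcendence degree at least $\dim A'+n$.

The second is due to G. Smith and Vogt \cite[\S 2.3]{SV}. Let $C$ be a smooth ample curve on a smooth complex projective surface of irregularity zero, and let $n<C^2/9$. Then the locus $W_n(C)$ of effective divisor classes of degree $n$ contains no translate of a nonzero abelian subvariety.

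\begin{proof}[Proof of Theorem \ref{main}]
Let $1\leq d<p^2/18$. Embed $W_d(F_1)$ in $J_1$ using the point $\infty$, which is fixed by $\mu_p$, and let $W$ be its image under the isogeny (\ref{isog}). By Lemma \ref{torsion}, it suffices to show that $W_\delta(\BQ)$ consists of torsion points for almost all $\delta$.

Suppose not, and take $U$ and $\CJ$ from Proposition \ref{chabauty}. Over $\ov\BQ_p$, which we identify with $\BC$ as a field, let $Z\subset W$ be the Zariski closure of a germ of $U$. It is irreducible. Let $A'$ be the abelian subvariety generated by $Z-Z$. All multiplicities in (\ref{isog}) are at most two, so $\mathcal K_\CJ$ lies in an algebraic variety of dimension at most $(g+1)\#\CJ$. The theorem of Ax, applied to a translate of the germ, gives
\[\dim A'+(g-1)\#\CJ\leq\dim Z+(g+1)\#\CJ,\]
that is, $\dim A'\leq\dim Z+2\#\CJ$.

If $p=5$, then $d=1$ and $Z$ is the image of the curve. So $\dim A'=6$ and $\#\CJ\leq 2$, a contradiction. If $p\geq 7$, then
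\[2\#\CJ\leq(g-1)\#\CJ=\dim U\leq\dim Z,\]
and hence $\dim A'\leq 2\dim Z$. By Lemma \ref{sum}, $W+W$ contains a translate of a nonzero abelian subvariety. The inverse image of $W+W$ in $J_1$ is a finite union of translates of $W_{2d}(F_1)$, so $W_{2d}(F_1)$ contains one as well. But $F_1$ is a smooth plane curve with $F_1^2=p^2>18d$. This contradicts the theorem of Smith and Vogt.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dk}]
For $p\geq 17$ we have $p-1<p^2/18$. So for almost all $\delta$, a closed point other than $\infty$ of degree $d\leq p-1$ is the zero divisor of a function over $\BQ$ whose only pole is $\infty$, of order $d$. By (\ref{model}), the functions regular outside $\infty$ have the basis $X'^aY'^b$ with $a\geq 0$ and $0\leq b<p$, and these have the distinct pole orders $ap+b(p-1)$. Hence $d=p-1$, and the function is a multiple of $Y'-c$ with $c\in\BQ$. Its zeros lie on a rational line through $\infty$.
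\end{proof}

\end{document}
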